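\documentclass[11pt,oneside]{amsart}
\usepackage[top=25mm, bottom=25mm, left=20mm, right=20mm]{geometry}
\usepackage{amsfonts,amssymb,amsmath,amsthm,mathtools}
\usepackage[T1]{fontenc}
\usepackage{hyperref}
\allowdisplaybreaks
\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\DeclareMathOperator\poly{poly}
\DeclareMathOperator\Lip{Lip}
\DeclareMathOperator\dist{dist}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{Waring's problem and the circle method for generalized polynomials}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
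We develop the circle method for an arbitrary integer-valued generalized (or bracket) polynomial $g$, with no restriction on its degree, on the nesting of its brackets or on the Diophantine nature of its coefficients. We deduce that if $g\ge 0$ is not bounded on a set of density one, then there exists $s$ such that every large multiple of the greatest common divisor of its values is a sum of at most $s$ of them. The same holds when the variable is restricted to the primes, and for $g(n)\asymp n^d$ we obtain the Hardy--Littlewood asymptotic formula in both problems. The case $g(n)=n\lfloor n\sqrt2\rfloor$ of Waring's problem is due to Neale \cite{NL}. As a further application we prove that
\[
\lim_{N\to\infty}\frac{1}{\pi(N)}\sum_{p\le N}f(T^{g(p)}x)\quad\text{exists almost everywhere}
\]
for every integer-valued generalized polynomial $g$, every measure-preserving system and every bounded $f$. The common input is a Weyl-type inequality with polynomial bounds, whose proof rests on the factorization theorem of Green and Tao \cite{GT}.
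\end{abstract}
\maketitle

\section{Introduction}
In this paper we solve the Waring and Waring--Goldbach problems for generalized polynomials, see Theorems~\ref{Main} and~\ref{asymp}, and we apply the underlying exponential sum estimate to pointwise ergodic theory, see Theorem~\ref{erg}. We begin with some background.

\subsection{Introductory remarks}
The \emph{generalized polynomials} form the smallest class of sequences $\N\to\R$ which contains the real polynomials and is closed under sums, products and integer parts. Typical examples are
\[
n\lfloor n\alpha\rfloor,\qquad \big\lfloor\alpha n^2\lfloor\beta n\lfloor\gamma n^3\rfloor\rfloor\big\rfloor,\qquad \big\lfloor n^2\{\alpha n^5\}\big\rfloor .
\]
Their qualitative distribution is well understood through the work of Bergelson and Leibman \cite{BL}, who realized the bounded ones on nilmanifolds, see also \cite{BHS}. Additive problems and pointwise ergodic theorems need more. One has to know, uniformly in $\xi$ and with polynomial bounds, where the sums
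\begin{equation}\label{expsum}
\frac1N\sum_{n\le N}e(\xi g(n))
\end{equation}
can be large. For an ordinary polynomial this happens only near rationals with small denominator. That fact underlies the circle method proofs of the theorems of Hilbert and Kamke \cite{Ka,Va}, their analogues for primes \cite{Hua}, and the ergodic theorems of Bourgain \cite{Bo} and Nair \cite{Na}.

Brackets create new obstructions. Neale \cite{NL} found that for $n\lfloor n\sqrt2\rfloor$ they lie near the numbers $(a+b\sqrt2)/q$, and settled Waring's problem for this sequence. Daskalakis \cite{Da} extended the analysis to $n\lfloor n\sqrt k\rfloor$ with $k$ rational, deduced a pointwise ergodic theorem, and proposed developing the circle method for all generalized polynomials. Younis \cite{Yo} recently treated further bracket quadratics in a S\'ark\"ozy-type problem. These works compute the obstructions explicitly on the Heisenberg nilmanifold, using arithmetic properties of the coefficient. Waring's problem has also been studied for powers of Beatty sequences \cite{BGV} and for integer parts of Hardy field functions \cite{CKW}. We are not aware of an earlier Waring-type theorem, or of a pointwise ergodic theorem along primes, that allows arbitrary products and nestings of brackets.

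\subsection{Statement of results}
Throughout, $\cA$ is either $\N$ or the set $\mathbb P$ of primes. The corresponding weight $\omega$ is $1$ in the first case and $\vartheta(n)\coloneqq 1_{\mathbb P}(n)\log n$ in the second.

\begin{theorem}[Waring and Waring--Goldbach for generalized polynomials]\label{Main}
Let $g\colon\N\to\N_0$ be a generalized polynomial which is not bounded on any subset of $\cA$ of relative density one. Then there exists $s\in\N$ such that every sufficiently large multiple of $\gcd g(\cA)$ is a sum of at most $s$ elements of $g(\cA)$.
\end{theorem}

Mere unboundedness would not be enough. There is a generalized polynomial whose nonzero values are exactly the Fibonacci numbers \cite{BK}, and these are too sparse to form a basis. We derive Theorem~\ref{Main} from an asymptotic formula for
\[
R_s(m)\coloneqq\sum_{\substack{g(n_1)+\dots+g(n_s)=m\\ g(n_1),\dots,g(n_s)>0}}\omega(n_1)\cdots\omega(n_s).
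\]

\begin{theorem}[Asymptotic formula]\label{asymp}
Let $g\colon\N\to\N_0$ be a generalized polynomial and $d\in\N$, and assume that
\begin{equation}\label{growth}
g(n)\asymp n^d\quad\text{whenever } g(n)\ne0 .
\end{equation}
Then the limit $\sigma(\theta)\coloneqq\lim_{X\to\infty}X^{-1/d}\sum_{0<g(n)\le X}\omega(n)e(\theta g(n))$ exists for every $\theta\in\T$. There is $s_0$ such that for all $s>s_0$ we have, as $m\to\infty$,
\begin{equation}\label{formula}
R_s(m)=\Big(\frac{\Gamma(1+1/d)^s}{\Gamma(s/d)}\,\mathfrak S_s(m)+o(1)\Big)m^{s/d-1},\qquad \mathfrak S_s(m)\coloneqq\sum_{\theta\in\T}\sigma(\theta)^se(-m\theta),
\end{equation}
and the series converges absolutely. If $\sigma(0)>0$, then there are $q\in\N$ and $b\in g(\cA)$ such that
\begin{equation}\label{positive}
\sup_{m}\big|\sigma(0)^{-s}\mathfrak S_s(m)-q1_{m\equiv sb\ (\mathrm{mod}\ q)}\big|\to0\quad\text{as }s\to\infty .
\end{equation}
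\end{theorem}

For example, if $\alpha>0$ is any irrational number and $s$ is large, then every large $m$ has $\asymp m^{s/2-1}$ representations as a sum of $s$ numbers $n\lfloor n\alpha\rfloor$. For $\alpha=\sqrt k$ and $\omega=1$, the coefficient $\sigma((a+b\sqrt k)/q)$ is $k^{-1/4}$ times the arithmetic factor computed in \cite{NL,Da}.

Both theorems rest on the following estimate.

\begin{theorem}[Weyl inequality for generalized polynomials]\label{weyl}
Let $g\colon\N\to\Z$ be a generalized polynomial. There exist $C=C(g)$ and sets $\Theta_\delta\subseteq\T$, $\delta\in(0,1/2)$, with $|\Theta_\delta|\le\delta^{-C}$, such that for all $N\in\N$, $1\le X\le X'\le\infty$ and $\xi\in\T$,
\[
\Big|\sum_{\substack{n\le N\\ X\le|g(n)|\le X'}}e(\xi g(n))\Big|\ge\delta N\quad\Longrightarrow\quad\dist(\xi,\Theta_\delta)\le\frac{\delta^{-C}}{X}.
\]
For every $B\ge1$ there is $\delta_B>0$ such that the same holds for the sum weighted by $\vartheta$, provided that $(\log N)^{-B}\le\delta\le\delta_B$.
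\end{theorem}

The set $\Theta_\delta$ does not depend on $N$. It plays the role of the fractions with denominator at most $\delta^{-C}$. This independence is what makes the estimate usable for maximal functions.

\begin{theorem}[Pointwise ergodic theorem along $(g(p))_{p\in\mathbb P}$]\label{erg}
Let $g\colon\N\to\Z$ be a generalized polynomial and let $T$ be an invertible measure-preserving transformation of a probability space $(\Omega,\mu)$. Then for every $f\in L^\infty(\mu)$ the averages $\pi(N)^{-1}\sum_{p\le N}f(T^{g(p)}x)$ converge for $\mu$-a.e.\ $x$.
\end{theorem}

\subsection{Strategy}
\subsubsection{Minor arcs}
We write $g(n)=V(n,\lambda(n))$, where $V$ is an ordinary polynomial and $\lambda(n)$ is a lattice point following a polynomial curve in a nilpotent group $G$. Then \eqref{expsum} is an average along a polynomial sequence $h_\xi$ in an extension $G\ltimes\cP$, where $\cP$ is a space of polynomials on $G$. The passage to nilmanifolds goes back to \cite{BL}, and its use in the circle method to \cite{NL}.

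The new point is that we count the obstructions without computing them. Factorize $h_\xi$ into a smooth part, a part equidistributed in a subgroup $H$, and a rational part $\gamma$. At accuracy $\delta$ there are only $\delta^{-O(1)}$ possibilities for $H$ and the cosets $H\gamma(n)$, whatever $\xi$ and $N$ are. If the sum is large, then $H\cap\cP$ must vanish at a point attached to some $n$ in its range. Comparing two factorizations with the same data at that point gives $|(\xi-\xi')g(n)|\le\delta^{-O(1)}$. No separation of the frequencies is needed, and so no Diophantine condition appears.

\subsubsection{Major arcs}
Theorem~\ref{weyl} gives a Hua-type mean value bound without loss. It is therefore enough to understand finitely many arcs of length $O(N^{-d})$ at a time, and Leibman's qualitative theorem \cite{Lb} does this.

\subsubsection{Primes and ergodic averages}
The primes enter through the Gowers uniformity of the von Mangoldt function. For Theorem~\ref{erg} we also show that, for each $\xi$, the exponential sum changes appreciably at few lacunary scales. We then apply Bourgain's multi-frequency lemma, as in \cite{Bo,Da}.

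Section~\ref{setup} contains the preparatory material. Sections~\ref{major} and~\ref{minor} treat the major and minor arcs, and Section~\ref{input} records the mean value bound. Theorems~\ref{Main} and~\ref{asymp} are proved in Section~\ref{waring}, and Theorem~\ref{erg} in Section~\ref{ergodic}.

\subsection{Further directions}
We obtain no useful value of $s_0$, and it would be interesting to find the least one for natural families such as $n\lfloor n\alpha\rfloor$. One may also ask for a power saving in \eqref{formula} when the coefficients are algebraic. Finally, Theorem~\ref{erg} is proved here only for bounded functions.

\section{Notation}
We write $e(x)=e^{2\pi ix}$, $[N]=[1,N]\cap\Z$ and $\T=\R/\Z$, and $\|x\|$ is the distance from $x$ to $\Z$. Implied constants, and the positive constants $c,C$, may depend on $g$ and on the nilmanifolds attached to it. For $M\ge2$ the notation $M^{O(1)}$ absorbs such constants. A \emph{progression} is an arithmetic progression. A subset of $\R^m$ is \emph{semialgebraic of complexity} $O(1)$ if it is a Boolean combination of $O(1)$ polynomial inequalities of degree $O(1)$, with arbitrary coefficients.

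For nilmanifolds we use the terminology of \cite[Sections 1 and 2]{GT}. The group $G$ is always connected and simply connected, and $G/\Gamma$ carries a fixed filtration $G_\bullet$ and an adapted Mal'cev basis. The words polynomial and semialgebraic refer to the Mal'cev coordinates, in which the group operations, $\exp$ and $\log$ are rational polynomial maps. We write $|x|$ for the maximum of the absolute values of the coordinates of $x$. Polynomial maps $\R\to G$ of a given degree all belong to $\poly(\Z,G_\bullet)$ for one filtration, obtained by repeating the terms of the lower central series. Conversely, elements of $\poly(\Z,G_\bullet)$ are polynomial maps of degree $O(1)$, see \cite[Lemma 6.7]{GT}.

A connected rational subgroup $H\le G$ has \emph{height} $M$ if $Y_H\coloneqq H/(H\cap\Gamma)$ has an adapted Mal'cev basis consisting of $M$-rational combinations of the basis of $G/\Gamma$. There are $M^{O(1)}$ such subgroups. The unit cube in these coordinates is a fundamental domain for $Y_H$ on which $|x|\le M^{O(1)}$. The metric of $Y_H$ agrees with that of $G/\Gamma$ up to a factor $M^{O(1)}$. For these facts see \cite[Appendix A]{GT}. A sequence $(x_n)_{n\in[N]}$ in $Y_H$ is \emph{totally $\epsilon$-equidistributed} if
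\[
\Big|\frac1{|P|}\sum_{n\in P}F(x_n)-\int_{Y_H}F\Big|\le\epsilon\|F\|_{\Lip}
\]
for all Lipschitz $F$ and all progressions $P\subseteq[N]$ with $|P|\ge\epsilon N$.

\section{Setting up the circle method}\label{setup}
\subsection{Generalized polynomials and lattice points}
Let $G/\Gamma$ be a nilmanifold and $D\in\N$. Let $\cP$ be the span of the functions $y\mapsto P(xy)$, where $x\in G$ and $P$ is a real polynomial on $G$ of degree at most $D$. This space is finite-dimensional, invariant under left translations and spanned by rational polynomials. Hence $\cP_\Z\coloneqq\{P\in\cP:P(\Gamma)\subseteq\Z\}$ is a lattice in it. We let $\widetilde G=G\ltimes\cP$ be the group of pairs $x=(\bar x,P_x)$ with product
\begin{equation}\label{law}
xx'=\big(\bar x\bar x',\ P_{x'}+P_x(\bar x'\,\cdot)\big),
\end{equation}
and we put $\widetilde\Gamma=\Gamma\ltimes\cP_\Z$. One-parameter subgroups of $G$ act on $\cP$ polynomially, hence unipotently. So $\widetilde G$ is nilpotent by Engel's theorem, and $\widetilde G/\widetilde\Gamma$ is a nilmanifold. The formula
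\[
\exp(Z,P)=\Big(\exp Z,\int_0^1P(\exp(tZ)\,\cdot)\,dt\Big)
\]
shows that its Mal'cev coordinates and the product coordinates are polynomial functions of each other. We identify $\cP$ with the kernel of $x\mapsto\bar x$. It is a rational normal subgroup, and
\begin{equation}\label{conj}
xPx^{-1}=P(\bar x^{-1}\cdot)\qquad(x\in\widetilde G,\ P\in\cP).
\end{equation}

The next lemma is a version, adapted to our purposes, of the representation theorem of \cite{BL}.

\begin{lemma}[Lattice point representation]\label{rep}
Given finitely many generalized polynomials, there exist a nilmanifold $G/\Gamma$, a bounded semialgebraic fundamental domain $\cF\subseteq G$ and a polynomial map $a\colon\R\to G$ with the following property. Define $\lambda(n)\in\Gamma$ by
\[
z(n)\coloneqq a(n)\lambda(n)\in\cF .
\]
Then the coordinates of $z(n)$ are generalized polynomials, and for each of the given sequences $v$ there are polynomials $V$ on $\R\times G$ and $W$ on $G$ with $v(n)=V(n,\lambda(n))$ and $\{v(n)\}=W(z(n))$.
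\end{lemma}
\begin{proof}
For given data, the sequences $V(n,\lambda(n))$ form a ring containing the real polynomials. We start from the trivial group. It suffices to show that, for $v(n)=V(n,\lambda(n))$, the data can be extended so that $\lfloor v\rfloor$ enters the ring and $\{v(n)\}$ becomes a polynomial in $z(n)$.

Take $\cP$ containing every $V(t,\cdot)$. Choose a basis of $\cP_\Z$ consisting of the constant $1$ and of polynomials vanishing at $1_G$, and let $\cF'$ be the set of elements of $\cP$ with all coefficients in $[0,1)$. Put $\widetilde\cF=\cF\times\cF'$ and $\widetilde a(t)=(a(t),V(t,\cdot))$. By \eqref{law}, $\widetilde\cF$ is a fundamental domain, and $\widetilde\lambda(n)=(\lambda(n),P_n)$, where $P_n\in\cP_\Z$ is determined by
\[
P_n+V(n,\lambda(n)\,\cdot)\in\cF'.
\]
The coefficients of $-P_n$ are thus integer parts of polynomials in $(n,\lambda(n))$. Evaluating at $1_G$ gives $P_n(1_G)=-\lfloor v(n)\rfloor$ and $P_{\widetilde z(n)}(1_G)=\{v(n)\}$. The old $\lambda(n)$ and $z(n)$ are the projections of the new ones, so earlier representations persist.
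\end{proof}

Substituting $\lambda(n)=a(n)^{-1}z(n)$, we also obtain a finite expansion
\begin{equation}\label{expand}
g(n)=\sum_{i\ge0}n^iF_i(z(n))
\end{equation}
with polynomials $F_i$ on $G$.

\subsection{The factorization theorem}
\begin{theorem}[Green and Tao]\label{fact}
Fix $G/\Gamma$ and $A\ge1$. For $M_0\ge2$, $N\in\N$ and $h\in\poly(\Z,G_\bullet)$ there are $M\in[M_0,M_0^{O_A(1)}]$, a subgroup $H$ of height $M$ and a factorization $h=\eps h'\gamma$ in $\poly(\Z,G_\bullet)$, with $h'$ taking values in $H$, such that:
\begin{enumerate}
\item[(i)] $\eps$ is $(M,N)$-smooth: $d(\eps(n),1_G)\le M$ and $d(\eps(n),\eps(n-1))\le M/N$ for $n\in[N]$;
\item[(ii)] $(h'(n))_{n\in[N]}$ is totally $M^{-A}$-equidistributed in $Y_H$;
\item[(iii)] $\gamma$ is $M$-rational, and $\gamma(n)\Gamma$ has a period $q\le M$.
\end{enumerate}
Moreover, let $\gamma_r$ be the element of the unit cube with $\gamma_r\Gamma=\gamma(r)\Gamma$. Then $H_r\coloneqq\gamma_r^{-1}H\gamma_r$ has height $M^{O(1)}$, and {\rm(ii)} and {\rm(iii)} imply that
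\begin{equation}\label{conjeq}
\big(\gamma_r^{-1}h'(n)\gamma_r\big)_{n\in[N]}\ \text{ is totally $M^{-cA+O(1)}$-equidistributed in $Y_{H_r}$,}
\end{equation}
where $c$ and the $O(1)$ terms do not depend on $A$.
\end{theorem}
The first part is \cite[Theorem 1.19]{GT}. It holds uniformly over nilmanifolds of bounded dimension and degree with an $M_0$-rational Mal'cev basis. The second part is the Claim in \cite[Section 2]{GT2}. By \cite[Appendix A]{GT}, we have $|\eps(n)|\le M^{O(1)}$ on $[N]$, and the coordinates of $\gamma(n)$ are rationals with denominator $M^{O(1)}$.

\subsection{Weights and sharp cutoffs}
For $Q\ge2$ let
\[
\Lambda_Q(n)\coloneqq\sum_{q<Q}\frac{\mu(q)}{\varphi(q)}\sum_{b\in(\Z/q\Z)^\times}e(bn/q),
\]
where $\mu$ and $\varphi$ are the M\"obius and Euler functions. We use the following known estimate for the normalized Gowers norms. For every $k\ge2$ there is $c_k>0$ such that, for every $B\ge 1$,
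\begin{equation}\label{gowers}
\|\vartheta-\Lambda_Q\|_{U^k[N]}\lesssim_{k,B}Q^{-c_k}\qquad\text{if }2\le Q\le(\log N)^B .
\end{equation}
Indeed, Leng \cite{Le}, using \cite{LSS}, shows that the von Mangoldt function differs in $U^k[N]$ by less than any power of $1/\log N$ from its Cram\'er model of level $\exp((\log N)^{1/10})$. That model is within $O(Q^{-c_k})$ of $\Lambda_Q$ by \cite[Section 4]{KMTT}. Prime powers are negligible.

\begin{lemma}\label{primes}
Fix $G/\Gamma$. For $h\in\poly(\Z,G_\bullet)$, Lipschitz $F$, a progression $P\subseteq[N]$ and $2\le Q\le(\log N)^B$,
\[
\Big|\sum_{n\in P}(\vartheta-\Lambda_Q)(n)F(h(n)\Gamma)\Big|\lesssim_BQ^{-c}N\|F\|_{\Lip},
\]
where $c$ does not depend on $B$.
\end{lemma}
\begin{proof}
We use the cube argument of \cite[Section 11]{GT0}. Let $k\ge2$ exceed the degree of $G_\bullet$. For $\mathbf m\in\Z^k$ the point $(h(n+\iota\cdot\mathbf m)\Gamma)_{\iota\in\{0,1\}^k}$ lies on the Host--Kra cube nilmanifold \cite[Section 6]{GT}. On this compact manifold, the map forgetting the vertex $\iota=0$ is injective, see \cite[Appendix E]{GT0}. It is an immersion because $G_k$ is trivial. Hence, for smooth $F$, the value of $F$ at that vertex is a smooth function of the other vertices. A partition of unity and Fourier expansion give
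\[
F(h(n)\Gamma)=\sum_jc_j\prod_{\iota\ne0}F_{j,\iota}\big(h(n+\iota\cdot\mathbf m)\Gamma\big),\qquad|F_{j,\iota}|\le1,\quad\sum_j|c_j|\lesssim\|F\|_{C^r},
\]
for some $r=O(1)$. Average over the $\mathbf m$ with all $n+m_i\in[N]$ and apply the Gowers--Cauchy--Schwarz inequality. This yields
\[
\Big|\sum_{n\le N}f(n)F(h(n)\Gamma)\Big|\lesssim N\|F\|_{C^r}\|f\|_{U^k[N]}
\]
for every $f$. Restricting $f$ to a residue class does not increase its $U^k$ norm. The progression $P$ is the difference of two initial segments of a class, and segments contained in $[\sqrt N]$ are negligible. So \eqref{gowers} proves the lemma with $\|F\|_{C^r}$ in place of $\|F\|_{\Lip}$. Finally, $\sum_{n\le N}(\vartheta+|\Lambda_Q|)\lesssim_BN\log Q$ by Chebyshev's bound and orthogonality. It therefore suffices to mollify a Lipschitz $F$ at scale $Q^{-c_k/(2r)}$.
\end{proof}

\begin{lemma}[Weighted equidistribution]\label{disc}
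Fix $G/\Gamma$ and let $H$ have height $M\ge2$ and dimension $m$. Let $h\in\poly(\Z,G_\bullet)$ take values in $H$ and be totally $\epsilon$-equidistributed in $Y_H$ on $[N]$, where $N\ge1/\epsilon$. If $\omega=\vartheta$, assume that $\epsilon\ge(\log N)^{-B}$. Let $u_n\in[0,1)^m$ be the coordinates of the image of $h(n)$ in $Y_H$. Then, for every progression $P\subseteq[N]$,
\[
\Big|\sum_{n\in P}\omega(n)\Big(\phi(n/N,u_n)-\int_{[0,1)^m}\phi(n/N,u)\,du\Big)\Big|\lesssim_BM^{O(1)}\epsilon^cN,
\]
with exponents independent of $B$, in each of the following cases:
\begin{enumerate}
\item[(a)] $\phi(t,u)=F(u)$, where $F$ is a function on $Y_H$ with $\|F\|_{\Lip}\le M$;
\item[(b)] $\phi=1_\cS\, e(\Pi)$, where $\cS$ is semialgebraic of complexity $O(1)$ and $\Pi$ is $M$-Lipschitz on $[0,1]^{m+1}$.
\end{enumerate}
\end{lemma}
\begin{proof}
We may assume that $\epsilon$ is small.

(a) Assume that $\int F=0$. For $\omega=1$ the claim is the definition, short progressions being trivial. For $\omega=\vartheta$, extend $F$ to $G/\Gamma$ with Lipschitz norm $M^{O(1)}$ and apply Lemma~\ref{primes} with $Q=\epsilon^{-1/4}$. The function $\Lambda_Q$ is a combination of at most $Q^2$ indicators of residue classes with $1$-bounded coefficients. Its contribution is thus $O(Q^2M\epsilon N)$.

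(b) The $\tau$-neighbourhood in $Y_H$ of the boundary of a box $U\subseteq[0,1)^m$ has measure $M^{O(1)}\tau$. Approximating $1_U$ from above and below by Lipschitz functions, we deduce from (a) the required bound for $\phi(t,u)=1_U(u)$, with a smaller $c$.

Now cut $[0,1]^{m+1}$ into cubes of side $\tau$, a small power of $\epsilon$. The boundary of $\cS$ lies in the zero set of a nonzero polynomial of degree $O(1)$, so it meets $O(\tau^{-m})$ cubes, see \cite{Wo}. On every other cube $\phi$ is constant up to $O(M\tau)$. An interval of length $\tau N$ has weight $O(\tau N)$; for the primes this is the Brun--Titchmarsh inequality. Applying the bound for boxes to each cube, we obtain a total error $O(M\tau N+\tau^{-m-1}M^{O(1)}\epsilon^cN)$, which is acceptable.
\end{proof}

\section{Major arc estimates}\label{major}
Consider the data of Lemma~\ref{rep}. By Leibman's theorem \cite{Lb}, see also \cite[Corollary 1.12]{GT}, there is $q_0$ such that along each class $r$ modulo $q_0$ the sequence $a(n)\Gamma$ lies in a subnilmanifold $x_rL_r\Gamma/\Gamma$ and is totally equidistributed there. Here $x_r\in G$ and $L_r$ is a connected rational subgroup. Let $\rho_r$ be the Haar measure of this subnilmanifold, transported to $\cF$. It is carried by finitely many cosets $x_rL_r\lambda$ with $\lambda\in\Gamma$. Let $\rho$ be the average of the $\rho_r$ over all classes if $\omega=1$, and over the reduced classes if $\omega=\vartheta$.

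\begin{lemma}[Limiting distribution]\label{limit}
If $\phi$ is the product of a continuous function on $G$ and the indicator of a semialgebraic set, then $N^{-1}\sum_{n\le N}\omega(n)\phi(z(n))\to\int\phi\,d\rho$.
\end{lemma}
\begin{proof}
A semialgebraic subset of a coset $x_rL_r\lambda$ has relative boundary of measure zero. So $\phi$ defines a Riemann integrable function on each subnilmanifold, and it is enough to treat Lipschitz functions $F$ on $G/\Gamma$. This settles the case $\omega=1$.

If $F$ has mean zero on the $r$-th subnilmanifold, then $\sum_{n\le N,\,n\equiv r}\Lambda_Q(n)F(a(n)\Gamma)=o(N)$ for each fixed $Q$, by total equidistribution. Lemma~\ref{primes} gives the same with $\vartheta$ in place of $\Lambda_Q$. Constant functions are handled by the prime number theorem in progressions.
\end{proof}

For $g$ as in Theorem~\ref{asymp} we put
\[
S_X(\xi)\coloneqq\sum_{0<g(n)\le X}\omega(n)e(\xi g(n)),\qquad I(u)\coloneqq\int_0^1e(ut^d)\,dt .
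\]

\begin{proposition}[Major arc approximation]\label{majprop}
Assume \eqref{growth}. For every $\theta\in\T$ the limit $\sigma(\theta)$ exists, and $X^{-1/d}S_X(\theta+u/X)\to\sigma(\theta)I(u)$ locally uniformly in $u\in\R$.
\end{proposition}
\begin{proof}
Apply Lemma~\ref{rep} to $g$ and $\theta g$, so that \eqref{expand} holds and $\{\theta g(n)\}=W(z(n))$. Suppose that the largest $i$ with $\rho(F_i\ne0)>0$ exceeds $d$. Then Lemma~\ref{limit} gives infinitely many $n$ with $|g(n)|\gtrsim n^i$, which is impossible. Thus
\[
g(n)=n^d\big(F_d(z(n))+O(1/n)\big)
\]
outside a set of $\omega$-density zero. In the same way \eqref{growth} shows that $F_d\in\{0\}\cup[c,\infty)$ $\rho$-almost everywhere, for some $c>0$. Outside a set of $\omega$-density zero, therefore, $g(n)>0$ exactly when $F_d(z(n))\ge c$. Splitting the range of $F_d$ into short intervals and applying Lemma~\ref{limit} to each, we get
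\[
X^{-1/d}S_X(\theta)\to\int_{\{F_d\ge c\}}F_d^{-1/d}e(W)\,d\rho\eqqcolon\sigma(\theta).
\]
Hence $S_t(\theta)=\sigma(\theta)t^{1/d}+o(X^{1/d})$ uniformly for $t\le X$. The second assertion follows by partial summation.
\end{proof}

\section{Minor arc estimates}\label{minor}
Let $g\colon\N\to\Z$ be a generalized polynomial, and write $g(n)=V(n,\lambda(n))$ as in Lemma~\ref{rep}. By \eqref{expand}, the condition $X\le|g(n)|\le X'$ is semialgebraic in $(n,z(n))$. So the following proposition contains Theorem~\ref{weyl}.

\begin{proposition}[Minor arc estimate]\label{minprop}
Fix a bound for the complexity. There are $C$ and sets $\Theta_\delta\subseteq\T$ with $|\Theta_\delta|\le\delta^{-C}$, $\delta\in(0,1/2)$, having the following property. Let $\cS\subseteq\R\times\cF$ be semialgebraic within that bound, let $P\subseteq[N]$ be a progression, and suppose that $|g|\ge X>0$ on $E\coloneqq\{n\in P:(n,z(n))\in\cS\}$. If $\omega=\vartheta$, assume also that $(\log N)^{-B}\le\delta\le\delta_B$ for some $B\ge1$, where $\delta_B>0$ is sufficiently small. Then
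\begin{equation}\label{large}
\Big|\sum_{n\in E}\omega(n)e(\xi g(n))\Big|\ge\delta N
\end{equation}
implies that $\dist(\xi,\Theta_\delta)\le\delta^{-C}/X$.
\end{proposition}
\begin{proof}
Form $\widetilde G=G\ltimes\cP$, with $\cP$ containing every $V(t,\cdot)$. For $\xi\in[0,1]$ put
\[
h_\xi(t)\coloneqq\big(a(t),\xi V(t,\cdot)\big).
\]
Fix one filtration for which all the $h_\xi$ are polynomial sequences. Let $D=O(1)$ exceed the degree of every polynomial sequence for this filtration, and that of its logarithm. Let $A$ be a large constant, chosen in Step 2, and let $M_0$ be a large fixed power of $1/\delta$. For each pair $(\xi,N)$ we fix a factorization $h_\xi=\eps h'\gamma$ given by Theorem~\ref{fact}. Its parameter satisfies $M_0\le M\le M_1$, where $M_1=\delta^{-O(1)}$ does not depend on $(\xi,N)$.

If $N\le M_1^A$ and $E\ne\emptyset$, then $X\le\delta^{-O(1)}$, and the conclusion holds for any nonempty $\Theta_\delta$. So we consider only $N>M_1^A>D$.

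\medskip\noindent\textbf{Step 1: There are few types of factorization.}
Call the subgroup $H$, together with the sequence of cosets $(H\gamma(n))_{n\in\Z}$, the \emph{type} of $(\xi,N)$. We claim that there are only $M_1^{O(1)}$ types.

There are $M_1^{O(1)}$ choices for $H$. For $n\in[D]$ write $h'(n)=u\kappa$, with $\kappa\in H\cap\widetilde\Gamma$ and $|u|\le M^{O(1)}$. The coset $H\gamma(n)$ contains
\[
\kappa\gamma(n)=u^{-1}\eps(n)^{-1}h_\xi(n).
\]
The left-hand side has rational coordinates with denominator $M^{O(1)}$. The right-hand side has size $M^{O(1)}$, since $\xi\in[0,1]$ and $n\le D$. This leaves $M_1^{O(1)}$ choices for $H\gamma(1),\dots,H\gamma(D)$.

If two factorizations, with rational parts $\gamma$ and $\gamma'$, share $H$ and these cosets, then the polynomial $\log(\gamma'(n)\gamma(n)^{-1})$ lies in the Lie algebra of $H$ for $n\in[D]$. It therefore does so for all $n$, and the claim follows.

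\medskip\noindent\textbf{Step 2: A large sum has a resonant term.}
Let
\[
Z\coloneqq\{y\in G:\ P'(y)=0\text{ for all }P'\in H\cap\cP\}.
\]
Since $H\cap\cP$ is normal in $H$, \eqref{conj} shows that $Z$ is invariant under left multiplication by the projection $\bar H$ of $H$ to $G$. Call $n\in[N]$ \emph{resonant} if $\bar\eps(n)^{-1}z(n)\in Z$. We show that \eqref{large} forces $E$ to contain a resonant $n$.

For $t\in\R$, $x\in\widetilde G$ and $\lambda\in\Gamma$ put
\[
\chi(t,x,\lambda)\coloneqq1_\cS(t,\bar x\lambda)\,e(P_x(\lambda)).
\]
By \eqref{law}, for $\kappa\in\widetilde\Gamma$ and $P'\in\cP$ we have
\begin{equation}\label{equivariance}
\chi(t,x\kappa,\lambda)=\chi(t,x,\bar\kappa\lambda),\qquad\chi(t,xP',\lambda)=e(P'(\lambda))\,\chi(t,x,\lambda).
\end{equation}
For $n\in P$, the number $\chi(n,h_\xi(n),\lambda)$ equals $1_E(n)e(\xi g(n))$ if $\lambda=\lambda(n)$, and is zero otherwise.

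Fix a class $r$ modulo the period $q$. The common zero set of $H_r\cap\cP$ is $Z_r\coloneqq\bar\gamma_r^{-1}Z$, which is $\bar H_r$-invariant. For $t\in[0,1]$ and $u\in H_r$ define
\[
\Phi(t,u)\coloneqq\sum_{\lambda\in\Gamma\setminus Z_r}\chi\big(Nt,\eps(Nt)\gamma_ru,\lambda\big).
\]
By the first identity in \eqref{equivariance}, $\Phi(t,\cdot)$ is a function on $Y_{H_r}$. Its integral is zero. Indeed, $H_r\cap\cP$ is a rational normal subgroup of $H_r$, so we may integrate first over the torus $(H_r\cap\cP)/(H_r\cap\cP_\Z)$. By the second identity, each term of $\Phi$ transforms under this torus by the character $P'\mapsto e(P'(\lambda))$, which is nontrivial because $\lambda\notin Z_r$.

For $n\equiv r$ modulo $q$, write $h_\xi(n)=\eps(n)\gamma_ru_n\kappa_n$. Here $\kappa_n\in\widetilde\Gamma$, and $u_n$ represents $\gamma_r^{-1}h'(n)\gamma_r$ in the unit cube of $H_r$. By \eqref{equivariance}, only $\lambda=\bar\kappa_n\lambda(n)$ can contribute to $\Phi(n/N,u_n)$. Since $\bar\eps(n)^{-1}z(n)=\bar\gamma_r\bar u_n\lambda$, this $\lambda$ belongs to $Z_r$ exactly when $n$ is resonant. Thus, for $n\in P$ in our class,
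\[
\Phi(n/N,u_n)=1_E(n)\,1_{n\text{ is not resonant}}\,e(\xi g(n)).
\]

The polynomial map $t\mapsto\eps(Nt)$ has coefficients of size $M^{O(1)}$, because it has that size at the points $n/N$, $n\in[N]$. For $u$ in the unit cube, therefore, only $M^{O(1)}$ values of $\lambda$ contribute to $\Phi$. Each term has the form required in Lemma~\ref{disc}(b), with $M^{O(1)}$ in place of $M$. We apply that lemma with \eqref{conjeq} and sum over $\lambda$ and $r$. This gives
\[
\Big|\sum_{n\in E\text{ not resonant}}\omega(n)e(\xi g(n))\Big|\lesssim_BM^{O(1)-cA}N,
\]
where $c$ and the $O(1)$ term are independent of $A$ and $B$. For the primes the lemma applies because $M^A\le(\log N)^{O_{A,B}(1)}$. Choose $A$ so that the exponent is at most $-2$. The bound is then less than $\delta N$, provided that $M_0$ is large; for the primes this uses $\delta\le\delta_B$. So \eqref{large} gives a resonant $n\in E$.

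\medskip\noindent\textbf{Step 3: Comparing two frequencies.}
Suppose that $(\xi,N)$ and $(\xi',N')$ have the same type, that $N\le N'$, and that $n\in[N]$ is resonant for $(\xi,N)$. We claim that
\begin{equation}\label{compare}
|(\xi'-\xi)g(n)|\le M_1^{O(1)}.
\end{equation}

Let $\eps$ and $\eps'$ now denote the values at $n$ of the two smooth factors. Both have size $M_1^{O(1)}$. The elements $w\coloneqq\eps^{-1}h_\xi(n)$ and $w'\coloneqq\eps'^{-1}h_{\xi'}(n)$ both lie in $H\gamma(n)$, so $k\coloneqq w'w^{-1}\in H$. We have $h_{\xi'}(n)=h_\xi(n)\Delta$ with $\Delta\coloneqq(\xi'-\xi)V(n,\cdot)\in\cP$, and hence
\[
k=\eps'^{-1}\eps\cdot w\Delta w^{-1}.
\]
In particular $|\bar k|\le M_1^{O(1)}$. The Lie algebra of $H$ has a rational basis of height $M_1$, and the projection to the Lie algebra of $G$ is a fixed rational linear map. By Cramer's rule there is $k_0\in H$ with $\bar k_0=\bar k$ and $|k_0|\le M_1^{O(1)}$. Then $P_0\coloneqq k_0^{-1}\eps'^{-1}\eps$ is an element of $\cP$ of size $M_1^{O(1)}$, and by \eqref{conj}
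\[
k_0^{-1}k=P_0+\Delta(\bar w^{-1}\cdot)\in H\cap\cP .
\]
As $n$ is resonant, this polynomial vanishes at $y\coloneqq\bar\eps^{-1}z(n)=\bar w\lambda(n)$. That is,
\[
P_0(y)+(\xi'-\xi)g(n)=0.
\]
Since $|y|\le M_1^{O(1)}$, we obtain \eqref{compare}.

\medskip\noindent\textbf{Step 4: Choosing the centers.}
Let $L=M_1^{O(1)}$ be the bound in \eqref{compare}. To each instance of \eqref{large} attach the real interval $[\xi-L/X,\xi+L/X]$. Any two intervals of the same type intersect: apply Steps 2 and 3 to the instance with the smaller $N$, and use $|g(n)|\ge X$. Pairwise intersecting compact intervals have a common point. Let $\Theta_\delta$ consist of $0$ and one such point for each type, reduced modulo $1$. Step 1 bounds its cardinality, and the proof is complete.
\end{proof}

\section{The circle method input}\label{input}
\begin{proposition}[Hua-type inequality]\label{hua}
Assume \eqref{growth}.
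\begin{enumerate}
\item[(i)] For every $\delta>0$ there are a finite set $\Theta\subseteq\T$ and $U\ge1$ such that, for all large $X$, we have $|S_X(\xi)|\le\delta X^{1/d}$ whenever $\dist(\xi,\Theta)>U/X$.
\item[(ii)] There is $s_0>d$ such that $\int_\T|S_X|^{s_0}\lesssim X^{s_0/d-1}$ for $X\ge2$, and $\sum_\theta|\sigma(\theta)|^{s_0}<\infty$.
\end{enumerate}
\end{proposition}
\begin{proof}
Choose $N\asymp X^{1/d}$ such that all terms of $S_X$ have $n\le N$. For a small constant $c$, the terms with $g(n)\le c\delta^dX$ contribute at most $\delta N/2$. By Theorem~\ref{weyl}, the set $\{|S_X|\ge\delta N\}$ lies within $\delta^{-O(1)}/X$ of $\Theta_{\delta/2}$. This proves (i), and shows that the set has measure at most $\delta^{-C_1}/X$ for some $C_1$. For the primes this holds when $(\log N)^{-B}\le\delta/2\le\delta_B$.

Let $s_1>\max(C_1,d)$ be even and put $s_0=s_1+1$. For $\omega=1$, summing over dyadic $\delta$ gives $\int|S_X|^{s_1}\lesssim N^{s_1}/X$, and hence the bound for $s_0$. An even moment counts solutions of an equation, so for $\omega=\vartheta$ we get $\int|S_X|^{s_1}\lesssim(N\log N)^{s_1}/X$. The set where $|S_X|\le N(\log N)^{-s_1}$ therefore contributes $O(N^{s_0}/X)$ to the $s_0$-th moment. On its complement we sum over dyadic $\delta$ as before, with $B=s_1+1$.

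Finally, for any finite $\Theta$ the arcs $\|\xi-\theta\|\le1/X$, $\theta\in\Theta$, are disjoint when $X$ is large. Proposition~\ref{majprop} and the moment bound then give $\sum_{\theta\in\Theta}|\sigma(\theta)|^{s_0}\int_{-1}^1|I|^{s_0}\lesssim1$, uniformly in $\Theta$.
\end{proof}

\section{Proofs of Theorems~\ref{Main} and~\ref{asymp}}\label{waring}
\begin{proof}[Proof of Theorem~\ref{asymp}]
We have $R_s(m)=\int_\T S_m(\xi)^se(-m\xi)\,d\xi$. Fix $\delta\in(0,1)$ and take $\Theta$ and $U$ from Proposition~\ref{hua}(i). We are free to enlarge both. By part (ii) of that proposition, the set where $\dist(\xi,\Theta)>U/m$ contributes $O(\delta m^{s/d-1})$. For large $m$ the remaining arcs are disjoint, and Proposition~\ref{majprop} gives
\[
m^{1-s/d}R_s(m)=\sum_{\theta\in\Theta}\sigma(\theta)^se(-m\theta)\int_{-U}^UI(u)^se(-u)\,du+O(\delta)+o(1).
\]
The integral over $\R$ is the classical singular integral, and equals $\Gamma(1+1/d)^s/\Gamma(s/d)$, see \cite[Chapter 2]{Va}. The series $\mathfrak S_s(m)$ converges absolutely by Proposition~\ref{hua}(ii). If $\Theta$ and $U$ are large enough, completing the sum and the integral costs $O(\delta)$, uniformly in $m$. As $\delta$ is arbitrary, \eqref{formula} follows.

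Suppose that $\sigma(0)>0$. Then $|\sigma(\theta)|\le\sigma(0)$. Equality holds exactly when $e(\theta g(n))$ tends to a constant $\zeta(\theta)$ in probability, where $n$ is sampled from $\{0<g(n)\le X\}$ with weight $\omega$ and $X\to\infty$. Such $\theta$ form a subgroup of $\T$, on which $\zeta$ is a character. This subgroup is finite by Proposition~\ref{hua}(ii), so it equals $q^{-1}\Z/\Z$ for some $q$. Thus $\sigma(j/q)=\sigma(0)e(jb/q)$, where $b$ is any value of $g$ on $\cA$ in the dominant class modulo $q$. These frequencies contribute $q1_{m\equiv sb\ (\mathrm{mod}\ q)}$ to $\sigma(0)^{-s}\mathfrak S_s(m)$. The sum of $|\sigma(\theta)/\sigma(0)|^s$ over all other $\theta$ tends to zero by dominated convergence. This proves \eqref{positive}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Main}]
Consider the expansion \eqref{expand}. If $F_i=0$ $\rho$-almost everywhere for every $i\ge1$, then Lemma~\ref{limit} shows that $g$ is bounded on a subset of $\cA$ of relative density one. So there is a largest $d\ge1$ with $\rho(F_d\ne0)>0$. For small $c>0$ the set
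\[
E\coloneqq\{n\in\N:\ F_d(z(n))^2\ge c,\ \ F_i(z(n))=0\text{ for all }i>d\}
\]
has positive $\omega$-density. If $v$ is a generalized polynomial with $|v|<K$, then $1_{v\ge0}=1+\lfloor v/K\rfloor$ is one as well. Applying this to $F_d(z(n))^2-c$ and to $-F_i(z(n))^2$, we see that $g1_E$ is a generalized polynomial. It satisfies \eqref{growth} and has $\sigma(0)>0$.

By Theorem~\ref{asymp} there are $q$, $s$ and $b\in g(\cA)\cup\{0\}$ such that every large integer congruent to $sb$ modulo $q$ is a sum of $s$ elements of $g(\cA)$. The residues modulo $q$ of finite sums of elements of $g(\cA)$ form the subgroup generated by $\gcd g(\cA)$. Fix one such sum for each element of this subgroup. If $m$ is a large multiple of $\gcd g(\cA)$, we subtract the fixed sum congruent to $m-sb$ and represent the remainder with $s$ terms.
\end{proof}

\section{Proof of Theorem~\ref{erg}}\label{ergodic}
For a Lipschitz function $m(\xi)=\sum_kc_ke(k\xi)$ on $\T$ we have $\sum|c_k|<\infty$, and we put $T[m]f\coloneqq\sum_kc_k\,f\circ T^k$. We write $T_\Z[m]$ when $T$ is the shift on $\Z$. Fix a smooth even function $\eta$, nonincreasing on $[0,\infty)$, with $1_{[-1/2,1/2]}\le\eta\le1_{[-1,1]}$.

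\subsection{Localization}
By partial summation it suffices to consider $N^{-1}\sum_{n\le N}\vartheta(n)f(T^{g(n)}x)$. We use the notation of Section~\ref{major}. For $\rho_r$-almost every $z_0$, the point $z_0$ lies in the interior of $\cF$ relative to its coset $x_rL_r\lambda$, and each $F_i$ either vanishes on the whole coset or is nonzero at $z_0$. The cosets form a locally finite family. So $z_0$ has a neighbourhood $\mathcal U\subseteq G$ with two properties:
\begin{itemize}
\item if $n\equiv r$ modulo $q_0$, $\lambda\in\Gamma$ and $a(n)\lambda\in\mathcal U$, then $\lambda=\lambda(n)$;
\item on the set of such $n$, either $g(n)=F_0(z(n))$, or there is $d\ge1$ with $|g(n)|\asymp n^d$ for large $n$.
\end{itemize}
Since $f$ is bounded, we may discard sets of small $\vartheta$-density. By a partition of unity and Lemma~\ref{limit}, it therefore suffices to prove convergence after inserting a weight
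\[
\psi(n)\coloneqq1_{n\equiv r\ (\mathrm{mod}\ q_0)}\,\phi(z(n)),\qquad\phi\in C_c^\infty(\mathcal U).
\]
If $g(n)=F_0(z(n))$ on the support of $\psi$, then $g$ takes finitely many values there, and convergence follows from the limiting distribution of $z(n)$ on the class $r$. So assume that $d\ge1$.

Again because $f$ is bounded, it suffices to prove convergence along $N_j=\lfloor\beta^j\rfloor$ for each $\beta>1$. Put $X_j=\beta^{dj}$ and
\[
m_j(\xi)\coloneqq\frac1{N_j}\sum_{n\le N_j}\vartheta(n)\psi(n)e(\xi g(n)).
\]
We must show that $T[m_j]f$ converges almost everywhere. Constants may now depend on $\beta$ and $\psi$. Note that $m_j$ is bounded and $O(X_j)$-Lipschitz.

\subsection{Two properties of the multipliers}
\begin{lemma}\label{two}
For small $\delta>0$ the following hold.
\begin{enumerate}
\item[(i)] There is a set $\Theta'_\delta$ of at most $\delta^{-C}$ points such that $|m_j(\xi)|\le\delta$ whenever $j\ge\delta^{-1/4}$ and $\dist(\xi,\Theta'_\delta)\ge\delta^{-C}/(2X_j)$.
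\item[(ii)] For every $\xi$ there are $O(\delta^{-1/4})$ indices $j$ with $|m_{j+1}(\xi)-m_j(\xi)|>\delta$.
\end{enumerate}
\end{lemma}
\begin{proof}
For $j\ge\delta^{-1/4}$ we have $\delta\ge(\log N_j)^{-5}$, so our estimates for the primes are available.

(i) Discard the terms with $|g(n)|\le c\delta^dX_j$, and approximate $\phi$ within $c\delta$ by a step function on $\delta^{-O(1)}$ boxes. Then apply Proposition~\ref{minprop} to each box, with a fixed power of $\delta$.

(ii) It suffices to count the indices in $[\delta^{-1/4},j_0]$, uniformly in $j_0$. We run the iteration of \cite[Section 10]{GT} for $h_\xi$, letting the scale decrease. Start at $j_0$ with the trivial factorization, $H=\widetilde G$ and $M=\delta^{-2}$.

Suppose that we have a factorization $h_\xi=\eps h'\gamma$, with $\delta^{-2}\le M\le\delta^{-O(1)}$, which has all the properties in Theorem~\ref{fact} at scale $N_{j_i}$ except perhaps (ii). Let $j_{i+1}\le j_i$ be the largest index in our range at which (ii) fails, and stop if there is none. Apply Theorem~\ref{fact} to $h'$ in $Y_H$ at scale $N_{j_{i+1}}$, with $M_0$ a large power of $M$. The resulting subgroup is proper. Otherwise we could split $[N_{j_{i+1}}]$ into progressions on which the new smooth factor is almost constant and the new rational coset is constant, and \eqref{conjeq} would show that (ii) holds after all. Multiplying the smooth factors together, and likewise the rational factors, gives a new factorization at scale $N_{j_{i+1}}$ with parameter $M^{O(1)}$, see \cite[Section 10]{GT}. The dimension of $H$ has dropped, so the process stops after $O(1)$ steps.

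Our range is thus covered by $O(1)$ intervals. On the interval with right endpoint $j_i$, a single factorization satisfies (ii) at every scale $N_j$, and its factor $\eps$ is $(M,N_{j_i})$-smooth. On the class $r$ we have $\psi(n)e(\xi g(n))=\Psi(h_\xi(n))$, where
\[
\Psi(x)\coloneqq\sum_{\lambda\in\Gamma}\phi(\bar x\lambda)e(P_x(\lambda))
\]
is a fixed smooth function on $\widetilde G/\widetilde\Gamma$. If $N_j\le M^{-2}N_{j_i}$, replacing $\eps(n)$ by $\eps(1)$ changes $m_j(\xi)$ by $O(1/M)$. For large $A$, Lemma~\ref{disc}(a) and \eqref{conjeq} then give
\[
m_j(\xi)=\sum_{r'\ (\mathrm{mod}\ q)}\Big(\frac1{N_j}\sum_{\substack{n\le N_j,\ n\equiv r\ (\mathrm{mod}\ q_0)\\ n\equiv r'\ (\mathrm{mod}\ q)}}\vartheta(n)\Big)\int_{Y_{H_{r'}}}\Psi(\eps(1)\gamma_{r'}u)\,du+O(1/M).
\]
By the Siegel--Walfisz theorem this is independent of $j$ up to $O(1/M)=O(\delta^2)$. The condition $N_j\le M^{-2}N_{j_i}$ excludes only $O(\log(1/\delta))$ indices of each interval, and the proof is complete.
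\end{proof}

\subsection{A multi-frequency estimate}
Write $\eta_{j,\theta}(\xi)\coloneqq\eta(X_j\|\xi-\theta\|)$. We use Bourgain's lemma \cite[Lemmas 4.4 and 4.13]{Bo} in the following form. If $\Theta$ consists of at most $K$ points, $K\ge2$, which are $4/X_{j_0}$-separated, $X_{j_0}\ge4$ and $|c_\theta|\le1$, then
\begin{equation}\label{bourgain}
\Big\|\sup_{j\ge j_0}\Big|T_\Z\Big[\sum_{\theta\in\Theta}c_\theta\eta_{j,\theta}\Big]f\Big|\Big\|_{\ell^2}\lesssim(\log K)^2\|f\|_{\ell^2}.
\end{equation}
Our frequencies need not be separated and our coefficients vary, so we need an extension.

\begin{lemma}\label{multi}
Let $K$ be large and $\Theta\subseteq\T$ with $|\Theta|\le K$. Let $\nu_j$, $j\ge0$, be Lipschitz functions on $\T$ with $|\nu_0|+\sum_j|\nu_{j+1}-\nu_j|\le1$ pointwise. Assume that, for $j\ge K$, the function $\nu_j$ is $KX_j$-Lipschitz and vanishes where $\dist(\xi,\Theta)>K/X_j$. Then
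\[
\big\|\sup_j|T_\Z[\nu_j]f|\big\|_{\ell^2}\lesssim(\log K)^2\|f\|_{\ell^2}.
\]
\end{lemma}
\begin{proof}
We partition the indices into $K^{O(1)}$ intervals $J$. We make $j$ a singleton if $j<K$, or if $X_j\|\theta-\theta'\|\in[K^{-10},K^{10}]$ for some $\theta,\theta'\in\Theta$. We cut the remaining indices so that on each $J$, for every $\theta\in\Theta$, the value $\nu_j(\theta)$ varies by at most $1/K$. By the Rademacher--Menshov inequality, Plancherel's theorem and the bound on the variation, the supremum over the left endpoints of the intervals has norm $O(\log K)\|f\|_{\ell^2}$.

Let $J$ be one of the remaining intervals, with left endpoint $j_0$. The condition $X_j\|\theta-\theta'\|<K^{-10}$ defines an equivalence relation on $\Theta$ which does not depend on $j\in J$. Let $\Theta_J$ be a set of representatives. It is $K^{10}/X_{j_0}$-separated. For $j\in J$ put
\[
r_j\coloneqq\nu_j-\sum_{\theta\in\Theta_J}\nu_j(\theta)\eta_{j,\theta}.
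\]
Then $|r_j(\xi)|\lesssim\min(1,KX_j\dist(\xi,\Theta_J))$, and $r_j(\xi)=0$ if $\dist(\xi,\Theta)>K/X_j$. The distances from $\xi$ to $\Theta_J$ and to $\Theta$ differ by at most $\|\theta-\theta'\|$ for some equivalent pair. For each of the at most $K^2$ pairs, the sum of $KX_j\|\theta-\theta'\|$ over the $j$ at which it is equivalent is $O(K^{-9})$. Hence $\sum_j|r_j|^2\lesssim\log K$ pointwise, where $j$ runs through all the remaining intervals. Now
\[
\nu_j-\nu_{j_0}=(r_j-r_{j_0})+\sum_{\theta\in\Theta_J}\big(\nu_j(\theta)-\nu_{j_0}(\theta)\big)\eta_{j,\theta}+\sum_{\theta\in\Theta_J}\nu_{j_0}(\theta)(\eta_{j,\theta}-\eta_{j_0,\theta}).
\]
The first term is controlled by the square function of the $r_j$. The second has coefficients of total size at most $1$, so it is dominated by the Hardy--Littlewood maximal function. The third is supported in
\[
\Xi_J\coloneqq\{\xi:\ (4X_{\sup J})^{-1}\le\dist(\xi,\Theta)\le X_{j_0}^{-1}\},
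\]
where $X_\infty=\infty$. By \eqref{bourgain}, its supremum over $j\in J$ has norm $O((\log K)^2\|\hat f1_{\Xi_J}\|_{L^2})$. The sets $\Xi_J$ have bounded overlap, so we conclude by summing the squares over $J$.
\end{proof}

\subsection{Concluding the argument}
For large $l$ let $\Theta^l\coloneqq\Theta'_{2^{-l}}$, and put
\[
\Pi_j^l(\xi)\coloneqq\begin{cases}1,&j<2^{l/4},\\ \eta\big(2^{-Cl}X_j\dist(\xi,\Theta^l)\big),&j\ge2^{l/4}.\end{cases}
\]
For fixed $\xi$, the sequence $1-\Pi_j^l(\xi)$ is nondecreasing in $j$. Where it is nonzero we have $|m_j(\xi)|\le2^{-l}$, by Lemma~\ref{two}(i). Summing Lemma~\ref{two}(ii) over dyadic $\delta\lesssim2^{-l}$, we find that $j\mapsto m_j(1-\Pi_j^l)$ has total variation $O(2^{-3l/4})$ at every point. Hence Lemma~\ref{multi} applies to
\[
\nu_j=c\,2^{3l/4}m_j(\Pi_j^{l+1}-\Pi_j^l),\qquad\Theta=\Theta^l\cup\Theta^{l+1},\qquad K=2^{O(l)}.
\]
We sum over $l\ge L$ and apply Calder\'on's transference principle to get
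\begin{equation}\label{tail}
\big\|\sup_j|T[m_j(1-\Pi_j^L)]f|\big\|_{L^2(\mu)}\lesssim L^22^{-3L/4}\|f\|_{L^2(\mu)}.
\end{equation}

Now fix $L$. For large $j$ the arcs around the points of $\Theta^L$ are disjoint, and
\[
m_j\Pi_j^L=\sum_{\theta\in\Theta^L}m_j(\theta)\eta_{j,\theta}+r_j,\qquad\sup_\xi\sum_j|r_j(\xi)|^2<\infty,
\]
as in the proof of Lemma~\ref{multi}. By the spectral theorem $\sum_j\|T[r_j]f\|_2^2<\infty$, so $T[r_j]f\to0$ almost everywhere. Each $m_j(\theta)$ converges by Lemma~\ref{limit}, once the data of Lemma~\ref{rep} have been extended to include $\theta g(n)$ and $n/q_0$. Each $T[\eta_{j,\theta}]f$ is a smoothly weighted average of the functions $e(-k\theta)f\circ T^k$, and converges almost everywhere by Birkhoff's theorem for the product of $T$ with a rotation.

Thus $T[m_j\Pi_j^L]f$ converges almost everywhere. Letting $L\to\infty$ in \eqref{tail} shows that $T[m_j]f$ does too, and Theorem~\ref{erg} is proved. \qed

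\end{document}
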